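\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wt}{\widetilde}
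\newcommand{\OO}{\operatorname{O}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PO}{PO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Rm}{Rm}

\title[The Jordan property for Lorentz isometry groups]
{The Jordan property for isometry groups of closed Lorentz manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the isometry group of a closed Lorentz manifold is Jordan in every
dimension; this was known up to dimension four. If the manifold is connected, we
show moreover that the isometry group has finitely many conjugacy classes of maximal
compact subgroups, and that its group of components is either virtually polycyclic or,
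modulo a finite normal subgroup, an arithmetic lattice in $\PO(1,d)$.
\end{abstract}

\maketitle

\section{Introduction}

The isometries of a closed smooth Lorentz manifold $(M,g)$ form a Lie group which can
have infinitely many connected components. For instance, the flat torus defined by a
rational Lorentz form $q$ on $\RR^n$ has isometry group $\OO(q,\ZZ)\ltimes T^n$.
The identity component of $\Isom(M,g)$ was classified up to local isomorphism by Adams
and Stuck \cite{AS} and by Zeghib \cite{Z1}. Less is known about the group of
components $\pi_0(\Isom(M,g))$. Piccione and Zeghib \cite{PZ} studied it in the
presence of a somewhere timelike Killing field. Frances \cite{F} proved that if
$\Isom(M,g)$ has a closed compactly generated subgroup of exponential growth, then
virtually, and modulo a compact normal subgroup, it is $\PSL(2,\RR)$ or a discrete
subgroup of $\PO(1,d)$. He left open whether $\Isom(M,g)$ is always compactly
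generated, and which discrete subgroups occur.

This paper is about finite groups of isometries. A group is called Jordan if each of its
finite subgroups contains an abelian subgroup whose index is bounded by a constant
depending only on the ambient group. Lie groups with finitely many components are Jordan
(see \cite{Po}), while diffeomorphism groups of closed manifolds need not be
\cite{CPS}. Mundet i Riera \cite{M} proved that $\Isom(M,g)$ is Jordan when $\dim M=4$,
using results on finite group actions which are special to that dimension. Our main
theorem removes the restriction.

\begin{theorem}\label{thm:main}
For every closed Lorentz manifold $(M,g)$, of any dimension, the group $\Isom(M,g)$ is Jordan.
\end{theorem}

The constant has to depend on $g$, already for $M=T^2\times S^2$
\cite[Theorem 1.2]{M}. We actually prove that finite groups of isometries come from
finitely many compact groups.

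\begin{theorem}\label{thm:compact}
Let $(M,g)$ be a closed connected Lorentz manifold. There are compact subgroups
$K_1,\dots,K_r\leq\Isom(M,g)$ such that every compact subgroup of $\Isom(M,g)$ is
conjugate to a subgroup of some $K_i$.
\end{theorem}

Both statements follow from a description of the group of components.

\begin{theorem}\label{thm:structure}
Let $(M,g)$ be a closed connected Lorentz manifold of dimension $n\geq2$ and let
$G=\Isom(M,g)$. One of the following holds.
\begin{enumerate}
\item The group $\pi_0(G)$ is virtually polycyclic.
\item There is a surjection with compact kernel from $G$ onto an arithmetic lattice of
$\PO(1,d)$, for some $2\leq d\leq n-1$, and the universal cover of $M$ is a warped
product $N\times_w\RR^{1,d}$ over a complete Riemannian manifold $N$.
\end{enumerate}
In particular, $\pi_0(G)$ is finitely presented and $G$ is compactly generated.
\end{theorem}

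Thus the first question of Frances has a positive answer, and the nonelementary
discrete groups in his theorem are arithmetic lattices. Flat tori realize both cases.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:compact}]
Assume first that $M$ is connected. Virtually polycyclic groups \cite[Chapter 8]{S} and
lattices of $\PO(1,d)$ \cite{B} have finitely many conjugacy classes of finite
subgroups. By Theorem \ref{thm:structure}, so does $\pi_0(G)$. Let $G_1,\dots,G_r$ be
the preimages in $G$ of representatives of these classes. Each $G_i$ has finitely many
components, so it has a compact subgroup $K_i$ containing a conjugate of each of its
compact subgroups \cite[Theorem 14.1.3]{HN}. A compact subgroup of $G$ has finite image
in $\pi_0(G)$, so Theorem \ref{thm:compact} follows. The $K_i$ are Jordan, hence $G$ is
Jordan. If $M$ is disconnected, the product of the isometry groups of its components is
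Jordan and has finite index in $\Isom(M,g)$.
\end{proof}

The passage to the groups $K_i$ follows the last step of \cite{M}. The proof of Theorem
\ref{thm:structure} builds on Zeghib's lightlike geodesic foliations \cite{Z2} and on
Gromov's use of level sets of the curvature \cite{G}. Frances combined these tools in
\cite{F}, where he obtained, under his growth hypothesis, an invariant compact locally
homogeneous submanifold and the description of it given in Section
\ref{s:semisimple}. We cannot assume any growth, since a priori $G$ might be an
infinite locally finite group, so we prove what we need directly. Our arguments use that
$\OO(1,n-1)$ has real rank one, and we do not know whether Theorem \ref{thm:main}
holds for other indefinite signatures.

Sections \ref{s:limit} and \ref{s:lie} contain preliminary lemmas. In Section
\ref{s:level} we choose a level set of the curvature, and Sections \ref{s:unipotent}
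and \ref{s:semisimple} analyse it according to its isotropy. The proof of Theorem
\ref{thm:structure} is completed in Section \ref{s:warped}.

\section{Limit fields of groups of isometries}\label{s:limit}

From now on $(M,g)$ is closed and connected, of dimension $n\geq 2$. Let
$O=\OO(1,n-1)$, with Lie algebra $\fo$, and let $\pi:P\to M$ be the bundle of
orthonormal frames. The solder form and the Levi-Civita connection give a coframe
$\omega:TP\to\RR^n\oplus\fo$. We call a vector field on $P$ \emph{constant} if
$\omega$ is constant on it. The group $\Isom(M,g)$ preserves $\omega$ and acts freely
and properly on $P$ (see \cite[\S2]{F}). In this section $G$ is any closed noncompact
subgroup of it.

The timelike lines of $T_xM$ form a hyperbolic space, whose ideal points are the null
lines. A timelike line $T$, with unit vector $t$, defines the Euclidean norm
$|v|_T^2=g(v,v)+2g(v,t)^2$, which we extend to tensors. Fix a smooth field $T_0$ of
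timelike lines and put $T_\phi=\phi^*T_0$. By properness, the distance from $T_0$ to
$T_\phi$ tends to infinity uniformly on $M$ as $\phi\to\infty$ in $G$. The derivative
$\nabla_vT_\phi$ is a vector tangent to hyperbolic space, and its hyperbolic norm
satisfies
\begin{equation}\label{eq:regular}
\|\nabla_vT_\phi\|\leq C|v|_{T_\phi}
\end{equation}
with $C$ independent of $\phi$: this holds for $T_0$ by compactness, and it is preserved
by pullback.

A \emph{limit field} is a field of null lines which is the uniform limit of
$T_{\phi_i}$ for some sequence $\phi_i\to\infty$. The set of limit fields is
$G$-invariant. It does not change if we change $T_0$ or pass to a subgroup of finite
index. The next lemma is due to Zeghib \cite{Z2}.

\begin{lemma}\label{lemma:limit}
Every sequence $\phi_i\to\infty$ has a subsequence defining a limit field. A limit
field $\ell$ is Lipschitz, and it is parallel along every $C^1$ curve tangent to
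$\ell^\perp$.
\end{lemma}

\begin{proof}
Let $t_0$ be a unit vector of $T_0$. Write $T_\phi=\RR(t_0+m)$ with $m$ in the unit
ball of $T_0^\perp$, and let $r$ be the distance from $T_0$ to $T_\phi$. At $m$ the
hyperbolic norm is at least $\cosh r$ times the Euclidean norm. By \eqref{eq:regular},
the Euclidean norm of $\nabla_vT_\phi$ is at most
$$C\big(|v|_{T_0}/\cosh r+\sqrt2\,|g(v,t_0+m)|\big).$$
So the $T_\phi$ are uniformly Lipschitz sections of a bundle of closed balls, and the
Arzel\`a--Ascoli theorem applies. If $T_{\phi_i}\to\ell$, the bound tends to $0$
uniformly along any curve tangent to $\ell^\perp$.
\end{proof}

The \emph{development} of a piecewise smooth path $c$ in $T_xM$ is the curve $\gamma$
starting at $x$ whose velocity is the parallel transport of $c'$ along $\gamma$.

\begin{lemma}\label{lemma:complete}
Let $\ell$ be a limit field. The development of any path $c:[0,1]\to\ell(x)^\perp$ is
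defined on all of $[0,1]$, and $\ell$ is parallel along it.
\end{lemma}

\begin{proof}
Choose null vectors $X\in\ell(x)$ and $X'$ with $g(X,X')=-1$, identify their orthogonal
complement with $\RR^{n-2}$, and transport these data along $\gamma$. We use the upper
half-space coordinates $(h,b)\in\RR_{>0}\times\RR^{n-2}$ of the unit vector
$h^{-1}(X'+b+\frac12(|b|^2+h^2)X)$, so that $\RR X$ is the point $\infty$. Write
$c'=e+aX$ with $e\in\RR^{n-2}$. By \eqref{eq:regular}, the coordinates of $T_\phi$ along
$\gamma$ satisfy
\begin{equation}\label{eq:gronwall}
|h'|+|b'|\leq C'\big(|a|+|e|(h+|b|)\big).
\end{equation}
Hence $\log(1+h+|b|)$ is Lipschitz, uniformly in $\phi$. If $T_{\phi_i}\to\ell$, it
follows that $T_{\phi_i}$ tends to $\infty$ at each point of $\gamma$. So $\ell$ is
parallel.

Suppose that $\gamma$ is only defined on $[0,s_0)$. Then the parallel frame leaves every
compact subset of $P$. The coordinates of $T_0$ are Lipschitz, so they converge to an
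ideal point $(0,b_0)$. Each $T_\phi$ is at bounded distance from $T_0$, because $M$ is
compact, so it converges to the same point. Integrating \eqref{eq:gronwall} backwards
bounds $h+|b|$ at $x$ independently of $\phi$. This contradicts $T_{\phi_i}\to\ell$.
\end{proof}

For a tensor $v$ over a Lorentz vector space, let $\cN(v)$ be the set of null lines
$\ell$ such that $|v|_T$ is bounded along a ray ending at $\ell$. Equivalently, $v$ has
no component of negative weight for a boost under which $\ell$ has weight $1$.

\begin{lemma}\label{lemma:weights}
If $T_i\to\ell$ and $|v|_{T_i}$ is bounded, then $\ell\in\cN(v)$. If $\cN(v)$ has at
least two elements and spans $V$, then $\SO^0(V)$ fixes $v$, and $\cN(v)$ consists of
all the null lines of $V$.
\end{lemma}

\begin{proof}
There are rotations $k_i\to1$ such that $k_iT_i$ lies on a fixed ray ending at $\ell$.
The components of negative weight of $k_iv$ tend to $0$, so those of $v$ vanish. If
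$\ell\neq\ell'$ both lie in $\cN(v)$, then $v$ has weight $0$ for the boost
$\ell\wedge\ell'$. These boosts span $\Lambda^2V=\mathfrak{so}(V)$.
\end{proof}

In particular, if $v$ is a bounded $G$-invariant tensor field, then
$\ell(x)\in\cN(v(x))$ for every limit field $\ell$.

\begin{lemma}\label{lemma:two}
Suppose that $G$ acts on a compact connected space $\Sigma$, preserving a probability
measure, and that $\Sigma\to M$ is equivariant. If $G$ preserves each of two everywhere
distinct continuous fields of null lines along $\Sigma$, then $\pi_0(G)$ is virtually
cyclic.
\end{lemma}

\begin{proof}
Take along $\Sigma$ a continuous field $T$ of timelike lines in the span of the two
fields. Let $c(\phi,x)$ be the logarithm of the $T$-norm of $d\phi$ on the first field.
Then $|c(\phi,x)|$ is the distance from $T$ to $\phi^*T$, so it tends to infinity
uniformly as $\phi\to\infty$. By connectedness $c(\phi,\cdot)$ then has constant sign.
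Hence $\phi\mapsto\int c(\phi,\cdot)$ is a proper homomorphism $G\to\RR$.
\end{proof}

\section{Closed subgroups and developing maps}\label{s:lie}

We use the following known results.
\begin{itemize}
\item (Auslander \cite[Theorem 8.24]{R}.) Let $R$ be a closed connected solvable normal
subgroup of a Lie group, and $E$ a closed subgroup with $E^0$ solvable. The closure of
$ER/R$ has solvable identity component.
\item (Mostow, Malcev \cite[Chapters II and III]{R}.) A closed subgroup of a connected
solvable Lie group has polycyclic group of components. A lattice in a simply connected
solvable Lie group meets the nilradical, and the center of the nilradical, cocompactly.
\item (Ponge and Reckziegel \cite{PR}.) Let a pseudo-Riemannian manifold have two
complementary orthogonal foliations, the first totally geodesic and the second umbilic
with parallel mean curvature. Then it is locally a warped product. If the leaves of the
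first foliation are complete, its universal cover is a warped product.
\end{itemize}
We write $N\times_wS$ for the metric $g_N+w^2g_S$.

\begin{lemma}\label{lemma:polycyclic}
Let $\cK$ be a Lie group, $R$ a closed connected solvable normal subgroup, $E$ a closed
subgroup, and $\Lambda$ a discrete normal subgroup of $E$. Put $D=\overline{ER}$ and
$B=\Lambda D^0\backslash\cK$. If $B$ is compact, or if the left action of $E$ on $B$
preserves a nonzero finite signed measure, then $\pi_0(E/\Lambda)$ is virtually
polycyclic.
\end{lemma}

\begin{proof}
The discrete group $D/\Lambda D^0$ is a quotient of $E$ and acts freely and properly on
$B$. Either hypothesis makes it finite. So $(E\cap D^0)\Lambda$ has finite index in
$E$, and it suffices to prove that $\pi_0(E\cap D^0)$ is polycyclic. We may therefore
assume that $D$ is connected, and enlarge $R$ to the radical of $D$.

The Lie algebra of $E^0R$ is normalized by the dense subgroup $ER$, so it is an ideal.
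Thus $D/R$ is an almost direct product $S_1S_2$, where $S_1$ is the image of a Levi
subgroup $L$ of $E^0$. Let $E'$ be the centralizer of $L$ in $E$. Its identity component
is solvable. The group $E'E^0$ has finite index in $E$, since Levi subalgebras are
conjugate and have finite outer automorphism group. So the image of $E'$ centralizes
$S_1$ and is dense modulo $S_1$. Its closure therefore contains all commutators of
$S_2$, hence $S_2$. By Auslander's theorem $S_2$ is trivial. Then $E=E^0(E\cap R)$, and
Mostow's theorem applies to $E\cap R$.
\end{proof}

\begin{lemma}\label{lemma:injective}
Let $\delta$ be a local diffeomorphism defined on a connected manifold with a cooriented
foliation of codimension one. Suppose that $\delta$ maps each leaf $L$ bijectively onto
a closed hypersurface $H_L$, which is determined continuously by any one of its tangent
hyperplanes. Suppose also that the leaves through distinct points of a positive
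transversal have disjoint images. Then $\delta$ is injective.
\end{lemma}

\begin{proof}
Let $L\neq L'$ be leaves which are not separated in the leaf space. By continuity
$H_L=H_{L'}$, so there are disjoint short transversals through $L$ and $L'$ with the
same image. Some leaf meets both. By the last hypothesis it does so at points with the
same image, which is impossible. Hence the leaf space is a connected Hausdorff
$1$-manifold. Any two leaves are then joined by a positive transversal, and so have
disjoint images.
\end{proof}

\section{An invariant level set of the curvature}\label{s:level}

Let now $G=\Isom(M,g)$. In proving Theorem \ref{thm:structure} we may assume that $G$
is noncompact. View $\kappa_m=(\Rm,\nabla\Rm,\dots,\nabla^m\Rm)$ as an $O$-equivariant
map from $P$ to a space of tensors. The derivative of $\kappa_m$ along a constant vector
field is a linear function of $\kappa_{m+1}$. Choose $m$ so that the largest rank
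attained by $d\kappa_m$ is as large as possible, and put $\kappa=\kappa_{m+1}$. Among the
points where $d\kappa_m$ has this rank, let $P^*$ be the set of those where the
$O$-orbit of $\kappa$ has the largest dimension. It is open and invariant under $O$ and
$G$.

On $P^*$ we have $\ker d\kappa=\ker d\kappa_m$. By Cartan's theorem on regular coframes
\cite[Chapter 14]{Ol}, this distribution is spanned, near each point, by lifts of local
Killing fields. Moreover, the value of $\kappa$ at a point determines both whether the
point lies in $P^*$ and the subspace $\omega(\ker d\kappa)$. Consequently, for
$v\in\kappa(P^*)$ the set $\kappa^{-1}(v)$ is a submanifold of $P^*$ which is
\emph{closed in $P$}. It is parallelized by the constant fields with values in a
subspace $\fk\subset\RR^n\oplus\fo$. These form a Lie algebra, with bracket
\begin{equation}\label{eq:bracket}
[(u,A),(u',A')]=\big(Au'-A'u,\ [A,A']-\Rm(u,u')\big).
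\end{equation}
If $Y$ is a component of $\kappa^{-1}(v)$, then $Y\to\Sigma:=\pi(Y)$ is a principal
bundle. Its group $I$ is open in the stabilizer $O_v$, which is algebraic.

\begin{lemma}\label{lemma:level}
One can choose $v$ and $Y$ so that the following holds.
\begin{enumerate}
\item The stabilizer $G'$ of $Y$ has finite index in $G$, and $\Sigma$ carries a
probability measure invariant under $G'$ and under the local Killing fields.
\item In the frames of $Y$, the space $T\Sigma$ contains $A\RR^n$ for every $A$ in the
Lie algebra of $I$.
\item The set $\cN(v)$ is nonempty. If it has at least two elements, $\Sigma$ is compact.
\end{enumerate}
\end{lemma}

\begin{proof}
Orbits of $O$ are locally closed, so the orbit space is countably separated. We can thus
disintegrate the volume of $\pi(P^*)$ along the map $x\mapsto O\kappa(x)$. This map and
the volume are invariant under $G$ and under local Killing fields. Using a countable
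dense subgroup of $G$, and countably many Killing fields and test functions, we see that
almost every conditional measure is invariant as well. Fix such a measure. It is carried
by countably many disjoint sets $\Sigma$, and one of positive measure has a finite
$G$-orbit. Finitely many components $Y$ lie over it. This proves (1).

The Killing fields span a distribution of constant rank on $\pi(P^*)$, which is
$T\Sigma$ along $\Sigma$. Any $A$ as in (2) is the derivative of a Killing field
$\zeta$ vanishing at a point $x\in\Sigma$. Hence
$Au=\lim_{\epsilon\to0}\zeta(\exp_x\epsilon u)/\epsilon$ lies in $T_x\Sigma$.

The set $\cN(v)$ contains the values of the limit fields. If it has two elements, let
$V$ be its span. By Lemma \ref{lemma:weights}, a set $\{T:|v|_T\leq C\}$ is invariant
under $\SO^0(V)$ and has no ideal points outside $V$. So it is compact modulo
$\SO^0(V)$. For large $C$ it contains $T_0$, read in any frame of $Y$. Since $Y$ is
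closed in $P$, it follows that $Y/\SO^0(V)$ is compact.
\end{proof}

We keep this choice for the rest of the paper. If $\cN(v)$ has exactly two elements,
Lemma \ref{lemma:two}, applied to the action of $G'$ on $Y/I^0$, shows that $\pi_0(G)$
is virtually cyclic. The next two sections treat the other cases.

\section{Level sets with unipotent isotropy}\label{s:unipotent}

\begin{proposition}\label{prop:unipotent}
If $\cN(v)$ is a single line $\ell_0$, then $\pi_0(G)$ is virtually polycyclic.
\end{proposition}

\begin{proof}
Every limit field is equal to $\ell_0$ in the frames of $Y$. Let $\fp\subset\fo$ be the
stabilizer of $\ell_0$, and let $\fn$ be its nilradical, which acts on the upper
half-space by horizontal translations. The algebraic group $O_v$ fixes $\ell_0$. It
contains no boost, since both null eigenlines would lie in $\cN(v)$. Hence
$U=O_v\cap\exp\fn$ is a vector group, cocompact in $I$. Let $\fu$ be its Lie algebra.
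The measure of Lemma \ref{lemma:level} lifts to a finite $G'$-invariant measure $\mu$
on $\Sigma'=Y/U$. The product of $\mu$ with the Haar measure of $U$ is invariant under
the local Killing fields, which are locally transitive on $Y$. So it is a constant
multiple of the volume defined by $\omega$.

\medskip\noindent\emph{Step 1: embedding $\wt Y$ in a Lie group.}
Let $\ff=\{(u,A)\in\fk:u\in\ell_0^\perp\}$. By Lemma \ref{lemma:limit} we have
$A\in\fp$ for all $(u,A)\in\ff$. So $\ff$ is a subalgebra, of codimension at most one.
A flow line of $(u,A)\in\ff$ projects to the development of a path with velocity
$e^{tA}u\in\ell_0^\perp$. By Lemma \ref{lemma:complete}, and because $Y$ is closed, the
fields of $\ff$ are complete on $Y$.

Let $\cK$ be the simply connected group of $\fk$, and let $\delta:\wt Y\to\cK$ be the
developing map, which pulls back the Maurer--Cartan form to $\omega$. If $\ff=\fk$, then
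$\delta$ is a diffeomorphism. Otherwise, by Lie's classification, the quotient of $\fk$
by the largest ideal contained in $\ff$ is $\RR$, $\mathfrak{aff}(\RR)$ or
$\mathfrak{sl}(2,\RR)$. The connected subgroup $\cK_\ff$ of $\ff$ is then closed, with
$\cK/\cK_\ff\simeq\RR$, and so it is simply connected. The orbits of $\ff$ map
bijectively onto its cosets, and $\delta$ is injective by Lemma \ref{lemma:injective}.

In both cases the group $E$ of lifts of elements of $G'$ acts properly on an open subset
of $\cK$ by left translations. So it is a closed subgroup of $\cK$, and $G'=E/\Lambda$
with $\Lambda=\pi_1(Y)$. Let $R$ be the radical of $\cK$, with Lie algebra $\fr$, and
let $B$ be as in Lemma \ref{lemma:polycyclic}. Then $\delta$ induces an equivariant map
$q:Y\to B$, and $R$ acts trivially on $B$ on the right. If $\fu\subset\fr$, then $q$
descends to $\Sigma'$, the measure $q_*\mu$ is invariant, and we are done. We assume
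from now on that $\fu\not\subset\fr$, and construct another invariant measure.

\medskip\noindent\emph{Step 2: an abelian ideal of $\ff$.}
Let $\fa=\fk\cap(\ell_0\oplus\fn)\supset\fu$. Since $\Rm$ has no negative weights,
$\Rm(\ell_0,\ell_0^\perp)\subset\fn$. So \eqref{eq:bracket} shows that $\fa$ is an
abelian ideal of $\ff$. Its image in the semisimple algebra $\fk/\fr$ is nonzero, so
$\ff$ does not map onto $\fk/\fr$. Therefore $\fk$ has a Levi factor
$\mathfrak{sl}(2,\RR)\oplus\fs'$ such that
$$\ff=\RR\eta\oplus\RR e\oplus\fs'\oplus\fr,\qquad
\eta,e\in\mathfrak{sl}(2,\RR),\quad[\eta,e]=2e.$$
The image of $\fa$ modulo $\fr$ is $\RR e$. Write $z\equiv\nu(z)e$ for $z\in\fa$.

The eigenvalues of $\ad\eta$ on $\fa$ are nonnegative. Indeed, take $e'\in\fa$ with
$[\eta,e']=2e'$ and $\nu(e')=1$. Then $e'-e$ lies in $[\fk,\fr]$, so it acts trivially
on the composition factors of the adjoint representation. On each of these, $\ad e$ is
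injective on the negative eigenspaces of $\ad\eta$. So $\ad e'$ is injective on the
negative eigenspaces in $\fk$, while it vanishes on $\fa$.

Take $z\in\fu\setminus\{0\}$ and $\xi\in\fk\setminus\ff$, and put $X=[z,[z,\xi]]$. Then
$\fa=\RR X\oplus\fu$. Let $\lambda:\fa\to\RR$ be the coefficient of $X$. The field $X$
commutes with $U$ and $\tr\ad X=0$, so it induces a $\mu$-preserving flow $x\mapsto x_t$
on $\Sigma'$.

\medskip\noindent\emph{Step 3: the drift.}
For a smooth section $\sigma:\Sigma'\to Y$, the curve $\sigma(x_t)$ has velocity
$X+\tau(x_t)$, for some $\tau:\Sigma'\to\fu$. Call $\sigma$ admissible if $\tau$ is
bounded. Admissible sections exist. Indeed, choose $\sigma(x)$ so that the coordinate
$b$ of $T_0$ in this frame is orthogonal to the translations in $U$. Along a flow line
of $X$ the frames differ from parallel ones by a translation of constant speed, and
\eqref{eq:gronwall} with $e=0$ bounds $b'$.

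Let $\bar X(x)\in\fa$ be the Birkhoff average of $X+\tau$. It exists almost everywhere
and is the same in both time directions. We shall use the following remark. If a
function $\Phi$ has bounded derivative $X\Phi$ along the flow, then the Birkhoff
averages of $X\Phi$ vanish almost everywhere, because $(\Phi(x_t)-\Phi(x))/t\to0$ in
measure. Replacing $\sigma$ by $\sigma\exp\beta$ adds $X\beta$ to $\tau$. So $\bar X$ does
not depend on the admissible section, and it is therefore $G'$-invariant.

We claim that $\nu(\bar X)$ does not vanish almost everywhere. Let
$A_s=e^{s\ad\eta}|_\fa$, and define $f_s:\Sigma'\to\Sigma'$ by
$f_s(x)=\sigma(x)\exp(-s\eta)U$. This map sends flow lines to flow lines, with speed
$\lambda A_s(X+\tau)$. On $\fk/\fa$ its differential is $e^{s\ad\eta}$. As
$\tr\ad\eta=0$, its Jacobian is
$$\lambda A_s(X+\tau)/\det A_s.$$
The function $s\mapsto\lambda A_s\bar X(x)$ is analytic and equals $1$ at $s=0$. So for
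almost every $s$ it is nonzero for almost every $x$, and then $f_s$ maps the flow line
of $x$ onto a whole flow line. The diffeomorphism $\exp(-s\eta)$ of $Y$ permutes the
$\fa$-orbits and preserves null sets. Hence the image of $f_s$ has full measure, and the
area formula gives
$$\mu(\Sigma')\det A_s\leq\int|\lambda A_s(X+\tau)|\,d\mu.$$
This holds for all admissible sections. The choice
$\beta(x)=L^{-1}\int_0^L\int_0^t\tau(x_r)\,dr\,dt$ replaces $\tau$ by its average over
time $L$. Letting $L\to\infty$, we may replace $X+\tau$ by $\bar X$ in the inequality.
If $\bar X\in\ker\nu$ almost everywhere, then by Step 2 the right hand side is at most
$C\det(A_s|_{\ker\nu})=Ce^{-2s}\det A_s$ for $s>0$. This is absurd for large $s$, and
the claim is proved.

\medskip\noindent\emph{Step 4: the measure.}
Let $\epsilon$ be the sign of $\nu(\bar X)$. Push forward
$\epsilon\,\nu(X+\tau)\,\mu$ by $q\sigma$. We obtain a finite signed measure on $B$, of
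total mass $\int|\nu(\bar X)|\,d\mu>0$. It does not depend on $\sigma$. Indeed, let
$\sigma'=\sigma\exp\beta$ be another admissible section and let $F\in C_c(B)$. Since
$\exp z$ acts on $B$ as $\exp(\nu(z)e)$ for $z\in\fa$, the function
$$\Phi(x)=\int_0^{\nu(\beta(x))}F\big(q\sigma(x)\exp(re)\big)\,dr$$
satisfies $X\Phi=F(q\sigma')\nu(X+\tau')-F(q\sigma)\nu(X+\tau)$. This is bounded, and
$\epsilon$ is invariant under the flow, so $\int\epsilon\,X\Phi\,d\mu=0$. As $G'$
permutes the admissible sections and preserves $\epsilon$ and $\mu$, the measure is
invariant. Lemma \ref{lemma:polycyclic} finishes the proof.
\end{proof}

\section{Level sets with semisimple isotropy}\label{s:semisimple}

We give $\wt\SL(2,\RR)$ its bi-invariant Lorentz metric of curvature $-1$, and we regard
Minkowski space as an abelian group.

\begin{proposition}\label{prop:semisimple}
Suppose that $\cN(v)$ has at least three elements. Then either $\pi_0(G)$ is virtually
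polycyclic, or the following holds.
\begin{itemize}
\item[$(*)$] Along $\Sigma$ the limit fields span a smooth integrable subbundle
$W\subset T\Sigma$ of rank at least $3$. Up to a homothety, its leaves are covered by a
group $S$ which is Minkowski space or $\wt\SL(2,\RR)$, and the limit fields lift to
left-invariant line fields on $S$.
\end{itemize}
\end{proposition}

\begin{proof}
By Lemma \ref{lemma:level}, the span of $\cN(v)$ defines a $G'$-invariant Lorentz
subbundle $V\subset T\Sigma$, of rank $d+1\geq3$, and $\Sigma$ is a closed Lorentz
manifold. Take $T_0\subset V$ along $\Sigma$. The restriction $G'\to\Isom(\Sigma)$ is
proper, and the limit fields of its image $\bar G$ are the restrictions of those of $G$.
It suffices to prove the first alternative for $\bar G$, or else $(*)$.

Local isometries fixing $x\in\Sigma$ realize $\SO^0(V_x)$. Invariance under this group
forces $V^\perp\subset T\Sigma$ to be integrable and totally geodesic. It also forces
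$V$ to be integrable, with umbilic leaves of parallel mean curvature and constant
curvature. The leaves of $V^\perp$ are complete, as they are spacelike and $\Sigma$ is
compact. So $\wt\Sigma=N\times_w\cL$, where $N$ is complete Riemannian and $\cL$ has
curvature $0$ or $\pm1$. Let $\delta:\cL\to\XX$ be the developing map to the simply
connected model. Let $\Lambda=\pi_1(\Sigma)$, and let $E$ be the group of lifts of
elements of $\bar G$. It acts by isometries on $N$ and by homotheties on $\XX$.

By a hyperplane we mean a maximal connected totally geodesic lightlike hypersurface
$H\subset\XX$. It separates $\XX$ into a past and a future, and $N\times H$ is totally
geodesic in $N\times_w\XX$. A limit field $\ell$ is parallel along $N$, so it comes from
$\cL$. By Lemma \ref{lemma:complete}, applied to $\Sigma$, the field $\ell^\perp$
integrates to a foliation of $\cL$, each leaf of which covers a hyperplane.

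\medskip\noindent\emph{Step 1: $\delta$ is injective.}
Let $\gamma$ be a future directed transversal, $L_t$ the leaf through $\gamma(t)$, and
$H_t=\delta(L_t)$. Suppose that $s<t$ and that a point $p\in H_s$ is in the open future
of $H_t$. Let $r$ be the last time in $[s,t]$ with $p\in H_r$. For $r'$ slightly larger
than $r$, the hyperplane $H_{r'}$ separates $p$ from $\delta\gamma(r)$. So it meets a
fixed arc joining these points in $H_r$. Lift the arc to $L_r$. On a tubular
neighbourhood of the lift $\delta$ is injective, and for $r'$ close to $r$ the trace of
$H_{r'}$ there is connected and lifts into $L_{r'}$. Thus $L_{r'}=L_r$, contradicting
$p\notin H_{r'}$.

So the $H_t$ move monotonically. Distinct hyperplanes which meet cross each other, hence
the $H_t$ are pairwise disjoint. This excludes de Sitter space, where any two
hyperplanes meet. In the other two models hyperplanes are simply connected, and Lemma
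\ref{lemma:injective} applies. We identify $\cL$ with an open subset of $\XX$. Its
boundary consists of at most two hyperplanes.

\medskip\noindent\emph{Step 2: the flat case.}
Disjoint hyperplanes are parallel, so each limit field is constant. If there are at
least three of them, then $\cL=\XX$ and $(*)$ holds. Otherwise, a subgroup of index at
most two of $E$ contains $\Lambda$ and is closed in $\Isom(N)\times\cK'$, where $\cK'$
is the group of homotheties fixing a null direction. The radical $R$ of $\cK'$ is
cocompact in $\cK'$, and $\Lambda$ is cocompact on $N$. Lemma \ref{lemma:polycyclic}
applies with $B$ compact.

\medskip\noindent\emph{Step 3: anti-de Sitter leaves are complete.}
From now on $\XX$ is the universal cover of the quadric $\la p,p\ra=-1$ in $\RR^{2,d}$.
Passing to a subgroup of finite index of $E$ and to a finite cover of $\Sigma$, we assume
that $E$ acts through $\Isom(\XX)^0$ and preserves each boundary hyperplane of $\cL$.
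Hyperplanes are the components of the sets $\la p,q\ra=0$, with $q$ null. For
independent $q,q'$ these sets are disjoint if and only if $\la q,q'\ra=0$. On each
component of $\{\la p,q\ra\neq0\}$, the gradient $\xi_q$ of $\log|\la p,q\ra|$ is a
complete unit vector field of divergence $d$. It depends only on the line $\RR q$.

Suppose that $\cL$ has a boundary hyperplane $H$, defined by $q$. Let $\cP$ be the
component of $\{\la p,q\ra\neq0\}$ adjacent to $H$ on the side of $\cL$. If
$\cP\subset\cL$, then $\xi_q$ defines a complete flow expanding the finite volume of
$\Lambda\backslash(N\times\cP)$, which is impossible. If $\cL\subset\cP$, then $\xi_q$
contradicts the divergence theorem on $\Sigma$. So a second boundary hyperplane, defined
by some $q'$, crosses $\partial\cP$, and $\la q,q'\ra\neq0$. The function
$\la p,q\ra\la p,q'\ra$ is then $\Lambda$-invariant, hence bounded on $\cL$. But a leaf
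close to $H$ is defined by a null vector $c\notin\RR q$ with $\la c,q'\ra\neq0$. On a
line $p+\RR c$ in this leaf with $\la p,q\ra\neq0$, the function is a nonconstant
polynomial. This contradiction shows that $\cL=\XX$.

\medskip\noindent\emph{Step 4: limit fields come from isotropic planes, and $d=2$.}
The lifts of $p\mapsto-p$ are isometries $\iota$ of $\wt\Sigma$ commuting with $E$. The
field $\iota^*T_0$ is $\Lambda$-invariant, so it is at bounded distance from $T_0$. The
same bound holds for the distance from $\iota^*T_\phi$ to $T_\phi$. Hence every limit
field $\ell$ is $\iota$-invariant. Its leaves therefore fill up entire sets
$\la p,q\ra=0$, and the corresponding $q$ are pairwise orthogonal. They span an
isotropic plane $\Pi$, preserved by $\Lambda$, and $\ell(p)=\Pi\cap p^\perp$. (This last
argument is that of \cite{Z3}. As pointed out in \cite{ABMZ}, it needs the
$\iota$-invariance.)

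Choose a smooth $\Lambda$-equivariant map $\theta:\wt\Sigma\to\Pi$ with
$\la\theta,p\ra=-1$. It is a section of an affine bundle. Following the geodesics of
$\XX$ with initial velocity $\theta-p$, and keeping the point of $N$ fixed, we obtain
maps of $\Sigma$ homotopic to the identity,
$$f_t(p)=tp+\tfrac12(t^{-1}-t)\theta,\qquad t>0.$$
Write $p=(\alpha,y,z)\in\Pi^*\oplus\RR^{d-2}\oplus\Pi$, so that
$\la p,p\ra=2\alpha(z)+|y|^2$. The volume of the quadric is a multiple of
$d\alpha\,dy\,da/|\alpha|$, where $da$ is Euclidean length along the lines of $\ell$.
The map $f_t$ multiplies $(\alpha,y)$ by $t$. On $\ell$, the differential of $\theta$ is
multiplication by a function $\tau$ on $\Sigma$. So the Jacobian of $f_t$ is
$$t^{d-2}\big(t^2+\tfrac12(1-t^2)\tau\big).$$
Its mean is $1$, since $f_t$ has degree one. Letting $t\to0$ gives $d=2$.

\medskip\noindent\emph{Step 5: the case $\XX=\wt\SL(2,\RR)$.}
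The two families of isotropic planes in $\RR^{2,2}$ give the left-invariant and the
right-invariant null line fields. Planes of different families meet in a line $\RR q$.
This line cannot be $\Lambda$-invariant, for then $\xi_q$ would again expand a finite
volume. So we may assume that all limit fields are left-invariant. If there are at least
three, $(*)$ holds. If there are two, Lemma \ref{lemma:two} applies to a subgroup of
index at most two.

Suppose that there is only one. In a left-invariant frame, the differential of an
element of $E$ is a constant element of $\PSL(2,\RR)$. We may assume that these elements
fix $\infty$ in the upper half-plane. Let $(h_\phi,b_\phi)$ be the coordinates of
$T_\phi$, and put $\beta_\phi=(b_\phi-b_0)/h_0$. This is a continuous function on
$\Sigma$. As $\phi\to\infty$ we have $|\beta_\phi|\to\infty$ uniformly. Otherwise
$\beta_{\phi_i}(x_i)$ would be bounded for some $\phi_i\to\infty$, so that
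$h_{\phi_i}/h_0\to\infty$ at $x_i$. Then $T_{\phi_i^{-1}}$, seen from $T_0$ at
$\phi_i(x_i)$, would not approach the limit field.

Write $\phi\succ\psi$ if $b_\phi>b_\psi$ everywhere. This relation is transitive and
invariant under right multiplication. By connectedness, every $\phi$ outside a compact
set satisfies $\phi\succ1$ or $1\succ\phi$. Fix $\psi\succ1$. We have
$\beta_{\psi^j}\geq\beta_\psi>0$ for $j\geq1$, so the powers of $\psi$ do not accumulate
at $1$. Thus $\psi^j\to\infty$, and $\beta_{\psi^{\pm j}}\to\pm\infty$ uniformly. Given
$\phi$, let $j$ be maximal with $\phi\succ\psi^j$. Then
$0<\beta_{\phi\psi^{-j}}\leq\beta_\psi$ at some point, so $\phi\psi^{-j}$ lies in a fixed
compact set. Hence $\la\psi\ra$ is cocompact, and $\pi_0(\bar G)$ is virtually cyclic.
\end{proof}

\section{Warped products and arithmetic lattices}\label{s:warped}

It remains to prove Theorem \ref{thm:structure} when $(*)$ holds. Let $\dim S=d+1$, let
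$k\in\{0,-1\}$ be the curvature of $S$, and let $\fs$ be its algebra of left-invariant
vector fields. We first spread the structure of $\Sigma$ over all of $M$.

\begin{lemma}\label{lemma:omega}
There is a connected open set $\Omega\supset\Sigma$ with $\wt\Omega=N\times_wS$, where
$N$ is a complete Riemannian manifold. On $\wt\Omega$ the limit fields are spanned by
elements of $\fs$, and they span $TS$. The function $(k-|\nabla w|^2)/w^2$ is bounded.
\end{lemma}

\begin{proof}
Let $F$ be the compact manifold of orthonormal frames of $W^\perp\subset TM|_\Sigma$.
Lift $W$ horizontally to $F$ by the normal connection. By Lemma \ref{lemma:weights}, a
smooth $G'$-invariant tensor field over $F$, built from $W$, is pointwise invariant
under $\SO^0(W)$. In particular it vanishes if it is a vector, a covector or a
$2$-form. So the lift of $W$ is integrable, and smooth $G'$-invariant functions are
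constant on its leaves. These leaves are covered by $S$.

A frame $y\in F$ over $x$ turns a path $c$ in $\RR^{n-d-1}$ into a path in $W_x^\perp$.
By Lemma \ref{lemma:complete} its development exists, and all limit fields are parallel
along it. Let $E_c(y)\in M$ be its endpoint, and let $\Omega$ be the set of all such
points. Parallel transport identifies the tangent space at $E_c(y)$ with
$W_x\oplus\RR^{n-d-1}$, so the derivatives of $E_c$ are invariant tensors as above. It
follows that $dE_c$ is, on the lift of $W$, a scalar $w_c$ times the identity of $W_x$,
with $w_c$ constant on the leaves. Let $c_u$ be $c$ followed by the segment
$u\in\RR^{n-d-1}$. Similarly, $\partial_uE_{c_u}$ takes values in $\RR^{n-d-1}$ and is
constant on the leaves, and it is the identity at $u=0$. Restrict $y$ to a leaf. If
$w_c\neq0$, then for small $u$ the map $(u,y)\mapsto E_{c_u}(y)$ is a local isometry
from a warped product with fibre $S$, in which the limit fields are left-invariant.

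In such a chart the planes tangent to $S$ have curvature $K=(k-|\nabla w|^2)/w^2$. If
$X$ lies in a limit field and $e\perp X$ is a unit vector tangent to $S$, then
$\Rm(X,e)e=KX$. Since $\Rm$ has no negative weights, the left side does not change when
we add a multiple of $X$ to $e$. So we can take $e\perp T_0$, and $|K|$ is bounded by a
constant depending only on $M$. In particular $|\nabla w|\leq C|w|$, and by Gronwall's
lemma $w_c$ never vanishes.

Thus $\Omega$ is open, connected and locally a warped product. The totally geodesic
leaves are complete, because their geodesics are developments. The theorem of Ponge and
Reckziegel gives the global decomposition.
\end{proof}

The elements of $\fs$ are Killing fields of $\wt\Omega$. Reversing the sign of $g$ along
a timelike one gives a Riemannian metric $g_R$. It is complete, being a warped product
of complete metrics. Let $\Lambda=\pi_1(\Omega)$.

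Suppose for the moment that $S=\RR^{1,d}$. Let $\cJ$ be the group of isometries of $N$
which multiply $w$ by a constant. It acts on $S$ by the inverse scalars. The isometries
of $\wt\Omega$ which preserve the two foliations form the group
$$\cG=(\OO(S)\times\cJ)\ltimes S.$$
Since $\Lambda$ fixes at least three null lines, which span $S$, it lies in
$\cG_0=(\{\pm1\}\times\cJ)\ltimes S$. Let $\cD$ be the closure of $\Lambda S$ in
$\cG_0$, and put $Z=\cD^0$, with Lie algebra $\fz$. The next argument is of Bieberbach
type; compare \cite{K}.

\begin{lemma}\label{lemma:torus}
The group $Z$ is abelian, and $Z/(Z\cap\Lambda)$ is compact.
\end{lemma}

\begin{proof}
The group $\cG_0$ preserves $g_R$ and acts properly. The preimage of $\Sigma$ is closed
and $\cD$-invariant, so $\Lambda$ is cocompact in $\cD$, and $Z\cap\Lambda$ is cocompact
in $Z$. By Auslander's theorem $Z$ is solvable. In its universal cover, the nilradical
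contains $S$ and acts on it by unipotent scalars. So $S$ lies in the center $Z_1$ of the
nilradical. The lattice meets $Z_1$ cocompactly, so its product with $Z_1$ is closed.
This product is dense, because $(Z\cap\Lambda)S$ is dense in $Z$. Hence $Z_1$ is the
whole group.
\end{proof}

\begin{lemma}\label{lemma:all}
For both types of $S$ we have $\Omega=M$.
\end{lemma}

\begin{proof}
Otherwise there is a smooth path $\gamma:[0,1]\to M$ with $\gamma([0,1))\subset\Omega$
and $\gamma(1)\notin\Omega$. Lift it smoothly to a path $p_s$ in $P$, and lift
$\gamma|_{[0,1)}$ to $\wt\Omega$. For a Killing field $\zeta$ of $\wt\Omega$, let
$\zeta(s)\in\RR^n\oplus\fo$ be the value of $\omega$ on its lift at $p_s$. This solves a
linear differential equation whose coefficients are continuous on $[0,1]$. So it has a
limit $\zeta(1)$, which depends linearly and injectively on $\zeta$. The Gram matrix of a
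basis of $\fs$ is $w^2$ times a constant matrix, so $w$ has a limit along $\gamma$.

If this limit is positive, then $g_R$ is comparable to $|\cdot|_{T_0}^2$ along $\gamma$.
The lift of $\gamma$ has finite $g_R$-length, so it converges in $\wt\Omega$. This is a
contradiction.

If the limit is $0$, then $S$ is flat by Lemma \ref{lemma:omega}. The limit values of
the elements of $\fs$ span an isotropic subspace, so some $\zeta\in\fs\setminus\{0\}$
has $\zeta(1)\in\fo\setminus\{0\}$. In a warped product
$\nabla\zeta=\pm\nabla\log w\wedge\zeta$, so
$$\tr(\nabla\zeta)^2=-2|\nabla\log w|^2g(\zeta,\zeta)\to0$$
along $\gamma$. Thus $\tr\zeta(1)^2=0$. By Lemma \ref{lemma:torus} there are
$t_j\to\infty$ and $z_j\to0$ in $\fz$ with $\exp(t_j\zeta)\in\Lambda\exp(z_j)$. The flow
of a Killing field moves each frame along a flow line of a constant vector field. So
for $s<1$ the time one flows of the constant fields $t_j\zeta(s)$ and $z_j(s)$ take
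$p_s$ to the same point of $P$. Letting $s\to1$, and then $j\to\infty$, we get
$\exp(t_j\zeta(1))\to1$ in $O$. So $\zeta(1)$ generates a relatively compact subgroup,
and $\tr\zeta(1)^2<0$. This is again a contradiction.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:structure}]
We have $\wt M=N\times_wS$. The group $E$ of lifts of isometries of $M$ permutes the
limit fields, so it preserves the two foliations.

Suppose that $S=\wt\SL(2,\RR)$. A Killing field is determined up to a constant by its
direction, so $E$ normalizes $\fs$. The group $\Lambda$ fixes three null lines of $\fs$,
so it centralizes $\fs$. Hence $\fs$ and $g_R$ descend to $M$, and we obtain a
homomorphism $G\to\Aut(\fs)$. It controls the $g_R$-norm of the differentials, so it is
proper. Its image contains the identity component. Therefore $\pi_0(G)$ is finite.

Suppose that $S=\RR^{1,d}$. Then $E$ is the normalizer of $\Lambda$ in $\cG$. Taking
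linear parts gives a homomorphism $G\to\PO(S)$, which is proper for the same reason. Let
$\Delta$ be its image. The group $E$ normalizes $Z$ and preserves the lattice
$\Gamma=\exp^{-1}(\Lambda)\subset\fz$, and $\fs\subset\fz$. So $\Delta$ is countable and
closed, hence discrete. Its limit set has at least three points and spans $S$, so its
Zariski closure contains $\PO(S)^0$ \cite{CG}. It remains to find an arithmetic lattice
inside $\Delta$.

Let $J$ be the closure of the projection of $E$ to $\cJ$, and put
$\cG_1=(\SO^0(S)\times J^0)\ltimes S$. As $\Lambda$ is cocompact on $N$, the closure of
its projection is cocompact in $J$. So $E\cap\cG_1$ maps onto a subgroup of finite index
of $\Delta$. Both $E$ and $\OO(S)\ltimes S$ normalize $\cD$, hence so does $\cG_1$. Being
connected, $\cG_1$ acts trivially on $\cD/Z$. It follows that $J^0/(Z/S)$ has a
cocompact central subgroup, so its Lie algebra is that of a compact group.

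Let $\cS\leq\cG_1$ be the preimage of the commutator subgroup of $\cG_1/Z$. Then $\cS/Z$
is locally the product of $\SO(S)$ and a compact semisimple group. The image $\Delta'$
of $E\cap\cS$ contains the commutator subgroup of a subgroup of finite index of
$\Delta$. So its Zariski closure still contains $\PO(S)^0$.

Let $\lambda_1,\dots,\lambda_m$ generate $\Lambda$. The maps
$c_j(s)=s\lambda_js^{-1}\lambda_j^{-1}$ are cocycles $\cS\to Z$. They lift to cocycles
$\wt\cS\to\fz$, and we obtain a homomorphism
$$\rho=(\Ad,c_1,\dots,c_m):\wt\cS\to\GL(\fz)\ltimes\fz^m.$$
The lattice $\Gamma$ gives the target an integral structure. An element of $\cS$
normalizes $\Lambda$ if and only if it normalizes $Z\cap\Lambda$ and all the $c_j$ take it
into $Z\cap\Lambda$. So the preimage of $E\cap\cS$ in $\wt\cS$ consists exactly of the
elements with integral image under $\rho$.

The image of the radical of $\wt\cS$ is unipotent. Hence $\rho(\wt\cS)$ is the identity
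component of a real algebraic group, whose reductive quotient is locally the product of
$\SO(S)$ and a compact group. Let $\mathbf L$ be the identity component of the Zariski
closure of the integral points of $\rho(\wt\cS)$. It is defined over $\mathbb Q$, and
these points are commensurable with $\mathbf L(\ZZ)$. They are Zariski dense, so
$\mathbf L$ has no nontrivial rational characters. Let $\mathbf L'$ be the quotient of
$\mathbf L$ by its unipotent radical. By the theorems of Borel and Harish-Chandra
\cite[Chapter 4]{PlR}, the image of $\mathbf L(\ZZ)$ in $\mathbf L'(\RR)$ is an
arithmetic lattice. Restriction to $\fs\subset\fz$ induces a homomorphism
$\mathbf L'(\RR)^0\to\PO(S)^0$. It is onto by the Zariski density of $\Delta'$, and it
has compact kernel by the description of $\rho(\wt\cS)$. So $\Delta'$ is an arithmetic
lattice. The discrete group $\Delta$ contains it, necessarily with finite index, and
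case (2) of the theorem holds.
\end{proof}

\end{document}
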